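\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{clm}[lem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Diff}{\mathrm{Diff}^1(M)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hs}{h_{\mathrm{hs}}}

\begin{document}

\title{Shub's entropy conjecture for a $C^1$ open and dense set of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every closed manifold Shub's entropy conjecture holds for a $C^1$ open and dense set of diffeomorphisms, and that the topological entropy is continuous at a $C^1$ generic diffeomorphism. The main step is a perturbation theorem. The entropy of any ergodic measure is almost attained by a horseshoe of a nearby diffeomorphism, and it is exceeded if the measure is not dominated. The construction resembles the scheme of trapping and closest returns used for the weak Palis conjecture.
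\end{abstract}
{\small\textbf{MSC 2020}: 37B40, 37C20, 37C29, 37D25, 37D30}

\section{Introduction}

There are two classical ways to bound the topological entropy $h(f)$ of a diffeomorphism from below. One is to find a horseshoe, which survives perturbations with its entropy unchanged. The other is to look at the action $f_*$ on real homology, which depends only on the homotopy class. Let $s(f)$ be the logarithm of the spectral radius of $f_*$.

\smallskip
\textbf{Entropy Conjecture}~\cite{Sh74}. \textit{A $C^1$ diffeomorphism of a closed manifold satisfies $h(f)\geq s(f)$.}
\smallskip

The inequality holds in dimension at most three by Manning~\cite{Ma75}, and for $C^\infty$ maps by Yomdin~\cite{Yo87}. Palis--Pugh--Shub--Sullivan~\cite{PPSS75} obtained it for an open and dense set of homeomorphisms in dimension different from four. For $C^1$ diffeomorphisms, Liao--Viana--Yang~\cite{LVY13} proved it away from homoclinic tangencies. Their set is open, but it is not dense in dimension three or more~\cite{As08}. On the other hand, a recent preprint~\cite{OA26} gives a noninvertible $C^1$ counterexample.

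Yomdin's theorem does not pass to $C^1$ limits because the entropy is not upper semicontinuous~\cite{Mi73}. This raises a second problem: is $h$ continuous at a $C^1$ generic diffeomorphism? The answer is yes away from tangencies~\cite{LVY13}. Buzzi--Crovisier--Fisher~\cite{BCF18} proved it among conservative diffeomorphisms with no dominated splitting.

Both problems depend on whether entropy can be transferred to horseshoes. Katok~\cite{Ka80} did this for hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms, and Gelfert~\cite{Ge16} for dominated hyperbolic measures of $C^1$ diffeomorphisms. It is also known after a $C^1$ perturbation on surfaces~\cite{WL18}, generically when the support has no dominated splitting~\cite{BCF18}, and in some partially hyperbolic classes~\cite{YZ18}. Here we treat all ergodic measures of all $C^1$ diffeomorphisms.

We need some notation. Let $M$ be a closed Riemannian manifold of dimension $d$. By a \textit{horseshoe} of $g$ we mean a hyperbolic set $\Lambda\cup g(\Lambda)\cup\dots\cup g^{n-1}(\Lambda)$, where $g^n|_\Lambda$ is conjugate to a full shift. Let $\hs(g)$ be the supremum of the entropies of the horseshoes of $g$, and zero if there is none.

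\smallskip
\textbf{Theorem 1}. \textit{Let $M$ be any closed manifold.}
\begin{enumerate}
\item \textit{The inequality $h(f)\geq s(f)$ holds on an open and dense subset of $\Diff$. More precisely, for $f$ in this subset, either $f$ has a horseshoe of entropy larger than $s(f)$, or $h=s$ on a neighborhood of $f$.}
\item \textit{The continuity points of $h:\Diff\to\mathbb R$ form a residual set.}
\end{enumerate}

Let $\mu$ be an ergodic measure of $f$ with positive entropy. At almost every $x$ write $T_xM=E(x)\oplus F(x)$, where $E$ is the sum of the Oseledets spaces with nonpositive exponent and $F$ is the sum of the others. Both are nontrivial by Ruelle's inequality. We call $\mu$ \textit{$N$-dominated} if
\[\|Df^N|_{E(x)}\|\,\|Df^{-N}|_{F(f^Nx)}\|\leq 1/2\quad\text{for $\mu$-almost every }x.\]
The entropy of such a measure is visible at a fixed scale. Write $h(f,\mathcal O)$ for the topological entropy of an open cover $\mathcal O$.

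\smallskip
\textbf{Theorem 2}. \textit{For every $f_0\in\Diff$ and $N\geq1$ there are a neighborhood $\mathcal W$ of $f_0$ and a finite open cover $\mathcal O$ of $M$ such that $h_\mu(f)\leq h(f,\mathcal O)$ for every $f\in\mathcal W$ and every $N$-dominated measure $\mu$ of $f$.}
\smallskip

When domination fails, we can create more entropy than the measure has.

\smallskip
\textbf{Theorem 3}. \textit{For every $f_0\in\Diff$ and every neighborhood $\mathcal U$ of $f_0$ there are a neighborhood $\mathcal V$ of $f_0$ and $N\geq1$ with the following property. If $f\in\mathcal V$ and $\mu$ is an ergodic measure of $f$ with positive entropy, then
\[\sup_{g\in\mathcal U}\hs(g)\geq h_\mu(f).\]
The inequality is strict if $\mu$ is not $N$-dominated.}
\smallskip

Theorem 1 follows from Theorems 2 and 3. The strict inequality is what makes the set in Theorem 1(1) open.

Our construction resembles the way Xiao--Zheng~\cite{XZ15}, following Crovisier~\cite{Cr10} and Bonatti--Gan--Wen~\cite{BGW07}, create horseshoes for the weak Palis conjecture. A trapping strip in the neutral direction takes the place of contraction. A closest return is then turned into a homoclinic orbit by a perturbation that the rest of the orbit avoids. We take analogous steps, though we use none of their theorems. Our neutral bundle has arbitrary dimension and need not be dominated, so we produce the trapping by perturbation. We must also treat exponentially many returns at once. Their perturbations conflict, and a random selection shows that a subfamily of almost full entropy is compatible.

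For the strict inequality we insert oscillations along tangencies, as in Newhouse~\cite{Ne78} and in~\cite{BCF18}. The difficulty is that $J$ oscillations have amplitude of order $1/J$, so few of the returns would meet them. We first compress the invariant manifolds of the returns towards a periodic family of hyperplanes, and place the oscillations there.

\smallskip
\textbf{Question}. Does Theorem 1 hold for noninvertible $C^1$ maps? Does its second part hold for vector fields with singularities?
\smallskip

The rest of the paper has four sections:
\begin{itemize}
\item Section 2 collects definitions, known facts and a gluing lemma;
\item Section 3 deduces Theorem 1 from Theorems 2 and 3;
\item Section 4 treats dominated measures and proves Theorem 2;
\item Section 5 builds the horseshoes and ends with the proof of Theorem 3.
\end{itemize}

\section{Preliminaries}

\subsection{Definitions and notations}

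Tangent spaces at nearby points are compared by parallel transport. The open $\varrho$-neighborhood of a set $Z$ is $B(Z,\varrho)$.

There is a constant $C_0\geq1$ with the following property. For every $\sigma\in(0,1)$, $M$ has a finite Borel partition into sets of diameter at most $\sigma$ such that any ball of radius $a\sigma$, $a\geq1$, meets at most $C_0a^d$ of them. The Voronoi partition of a maximal $\sigma/2$-separated set will do. We fix one such partition for each $\sigma$ and call its elements \textit{$\sigma$-cells}.

\subsubsection{Oseledets splitting}

Let $\pi^E,\pi^F$ be the projections of the splitting $E\oplus F$, and write $v^E=\pi^Ev$, $v^F=\pi^Fv$. Let $\chi^-\leq0$ be the largest exponent in $E$ and $\chi^+>0$ the smallest exponent in $F$. By Oseledets' theorem, for almost every $x$ and as $k\to+\infty$,
\begin{equation}\label{e.os}
\begin{aligned}
\|Df^k|_{E(x)}\|\ \text{ and }\ \|Df^k|_{E(f^{-k}x)}\|\quad&\text{are}\quad e^{k\chi^-+o(k)},\\
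\|Df^{-k}|_{F(x)}\|\ \text{ and }\ \|Df^{-k}|_{F(f^{k}x)}\|\quad&\text{are}\quad e^{-k\chi^++o(k)}.
\end{aligned}
\end{equation}

\subsubsection{Branches}

We describe hyperbolic maps in Shilnikov's cross form. Let $X=X^s\oplus X^u$ and $Y=Y^s\oplus Y^u$ be finite dimensional spaces with $\dim X^u=\dim Y^u$. Each is normed by the maximum of norms on its two factors. Let $G$ be a $C^1$ local diffeomorphism from an open subset of $X$ to $Y$.

\begin{defn}
A \textit{$K$-branch} of $G$ is a $C^1$ map $\Psi=(\Psi^s,\Psi^u)$ from the closed unit ball of $X^s\times Y^u$ to $Y^s\times X^u$ such that $\|\Psi\|\leq K$, $\|D\Psi\|\leq K$ and
\[G\big(\xi+\Psi^u(\xi,\zeta)\big)=\Psi^s(\xi,\zeta)+\zeta.\]
Its \textit{source} is the set of points $\xi+\Psi^u(\xi,\zeta)$. Branches are \textit{disjoint} if their sources are pairwise disjoint.
\end{defn}

Differentiating in $\zeta$ shows that the block $X^u\to Y^u$ of $DG$ is invertible on the source. So branches persist, by the implicit function theorem. If $G$ has $J$ disjoint $\frac14$-branches, then every map that is $C^1$ close to $G$ on a neighborhood of their sources has $J$ disjoint $\frac12$-branches.

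\begin{lem}\label{l.chain}
For $i\in\mathbb Z$ let $\Psi_i$ be a $\frac12$-branch of a map $G_i$ from $X_i$ to $X_{i+1}$. There is a unique sequence $v_i=\xi_i+\zeta_i$ in the unit balls with $(\xi_{i+1},\zeta_i)=\Psi_i(\xi_i,\zeta_{i+1})$. It satisfies $G_i(v_i)=v_{i+1}$. Changing the branches with $|i|>k$ moves $v_0$ by at most $2^{1-k}$.

Moreover $DG_i(v_i)$ maps the cone $\{\|w^s\|\leq\|w^u\|\}$ into the cone $\{\|w^s\|\leq\frac12\|w^u\|\}$ and expands its vectors by at least $2$. Its inverse has the same property with $s$ and $u$ exchanged.
\end{lem}

\begin{proof}
The equations define a $\frac12$-contraction of the product of the unit balls with the supremum metric, and they couple only adjacent indices. This gives the first paragraph. If $\tilde w=DG_i(v_i)w$, then
\[\max(\|\tilde w^s\|,\|w^u\|)\leq\tfrac12\max(\|w^s\|,\|\tilde w^u\|),\]
which gives the second.
\end{proof}

\subsection{Facts about entropy}

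For a finite partition $\mathcal A$, let $\mathcal A_n(x)$ be the atom of $\bigvee_{j=0}^{n-1}f^{-j}\mathcal A$ that contains $x$.

\begin{lem}\label{l.facts}
The following statements hold, where $\mu$ denotes an ergodic measure of $f$.
\begin{enumerate}
\item For a finite open cover $\mathcal O$, the function $f\mapsto h(f,\mathcal O)$ is upper semicontinuous, and $h(f,\mathcal O)\leq h(f)$.
\item The function $\hs$ is lower semicontinuous on $\Diff$, and $\hs\leq h$.
\item A $C^\infty$ diffeomorphism $f$ has an ergodic measure of entropy $h(f)$, and $h(f)\geq s(f)$.
\item Let $N(n,\varrho)$ be the least number of Bowen balls of length $n$ and radius $\varrho$ whose union has measure at least $1/2$. Then $h_\mu(f)=\lim_{\varrho\to0}\liminf_n\frac1n\log N(n,\varrho)$.
\item Let $\mathrm{Ret}_k(x)$ be the least $j\geq1$ with $f^jx\in\mathcal A_k(x)$. Then $\frac1k\log\mathrm{Ret}_k\to h_\mu(f,\mathcal A)$ almost everywhere.
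\end{enumerate}
\end{lem}

In item 1, $h(\cdot,\mathcal O)$ is an infimum of upper semicontinuous functions, see~\cite{LVY13}. Item 2 is the structural stability of hyperbolic sets~\cite{KH95}. Item 3 is due to Newhouse~\cite{Ne89} and Yomdin~\cite{Yo87}, item 4 to Katok~\cite{Ka80}, and item 5 to Ornstein--Weiss~\cite{OW93}.

\subsection{Gluing local perturbations}

\begin{lem}\label{l.glue}
For every neighborhood $\mathcal U$ of $f_0$ there are a neighborhood $\mathcal V$ of $f_0$ and numbers $\theta\in(0,\frac12)$, $\varrho_0>0$ with the following property. Let $Z_1,\dots,Z_k$ be finite sets whose neighborhoods $B(Z_i,\varrho_i)$, with $\varrho_i\leq\varrho_0$, are pairwise disjoint. Let $H_i:B(Z_i,\varrho_i)\to M$ be $C^1$ maps with
\begin{equation}\label{e.glue}
\dist(H_i(w),w)\leq\theta\varrho_i,\qquad\|DH_i(w)-\Id\|\leq\theta.
\end{equation}
Then for every $f\in\mathcal V$ there is $g\in\mathcal U$ that equals $f\circ H_i$ on each $B(Z_i,\varrho_i/2)$ and equals $f$ outside $\bigcup_iB(Z_i,\varrho_i)$.
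\end{lem}

\begin{proof}
Take smooth functions $\psi_i:M\to[0,1]$ supported in $B(Z_i,\varrho_i)$, equal to $1$ on $B(Z_i,\varrho_i/2)$, with $|\nabla\psi_i|\leq3/\varrho_i$. Put $H(w)=\exp_w(\psi_i(w)\exp_w^{-1}H_i(w))$ on $B(Z_i,\varrho_i)$ and $H(w)=w$ elsewhere. The $C^1$ distance from $H$ to the identity tends to zero with $\theta$ and $\varrho_0$, uniformly in all the data. So for $\theta,\varrho_0,\mathcal V$ small, $H$ is a diffeomorphism and $g=f\circ H\in\mathcal U$.
\end{proof}

\section{Proof of the main theorem}

\textit{Proof of Theorem 1}. (1) The function $s$ is nonnegative and locally constant. So $\mathcal H=\{f:\hs(f)>s(f)\}$ is open, and $\mathcal H\cup(\Diff\setminus\overline{\mathcal H})$ is open and dense. It suffices to prove $h(f_0)=s(f_0)$ for every $f_0\notin\overline{\mathcal H}$.

Choose a neighborhood $\mathcal U$ of $f_0$, disjoint from $\mathcal H$, on which $s$ has a constant value $s_0$. Then $\sup_{\mathcal U}\hs\leq s_0$. Theorem 3 gives $\mathcal V$ and $N$, and then Theorem 2 gives $\mathcal W$ and $\mathcal O$. By Theorem 3 and the variational principle, $h(f_0)\leq s_0$.

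For the reverse inequality we may assume $s_0>0$. Take $C^\infty$ diffeomorphisms $f_k\in\mathcal V\cap\mathcal W$ converging to $f_0$. By Lemma~\ref{l.facts}(3), $f_k$ has an ergodic measure $\mu_k$ of entropy at least $s_0$. If $\mu_k$ were not $N$-dominated, Theorem 3 would give $\sup_{\mathcal U}\hs>s_0$. So Theorem 2 applies to $\mu_k$, and
\[s_0\leq\limsup_kh(f_k,\mathcal O)\leq h(f_0,\mathcal O)\leq h(f_0).\]

(2) Since $\hs$ is semicontinuous, its continuity points form a residual set. Let $f$ be one of them and let $\delta>0$. Take an open neighborhood $\mathcal U$ of $f$ on which $|\hs-\hs(f)|\leq\delta$. Theorem 3 applies at every $g\in\mathcal U$, so
\[\hs(f)-\delta\leq\hs(g)\leq h(g)\leq\sup_{\mathcal U}\hs\leq\hs(f)+\delta.\]
Hence $h$ is continuous at $f$.\qed

\section{Entropy of dominated measures}

\subsection{Cones at a uniform scale}

Fix $f_0$ and $N$. Take $L\geq2$ and a neighborhood $\mathcal W$ of $f_0$ on which $\|Df^{\pm1}\|\leq L$. Let $\mu$ be an $N$-dominated measure of $f\in\mathcal W$. For almost every $x$ and unit vectors $e\in E(x)$, $u\in F(x)$,
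\[L^N|u-e|\geq|Df^Nu|-|Df^Ne|\geq\tfrac12L^{-N}.\]
So $\|\pi^E\|$ and $\|\pi^F\|$ are bounded by a constant $\ell_1$ that depends only on $L$ and $N$.

Put $\eta=L^{-N}/(8\ell_1)$. Since $Df_0^N$ is uniformly continuous, we can shrink $\mathcal W$ and find $\varepsilon_0>0$ such that
\[\big|\exp_{f^Nx}^{-1}f^N(\exp_xv)-Df^N(x)v\big|\leq\eta|v|\qquad(f\in\mathcal W,\ x\in M,\ |v|\leq\varepsilon_0).\]

\begin{lem}\label{l.cone}
For almost every $x$, if $|v|\leq\varepsilon_0$ and $|v^F|\geq|v^E|$, then $w=\exp_{f^Nx}^{-1}f^N(\exp_xv)$ satisfies $|w^F|\geq|w^E|$.
\end{lem}

\begin{proof}
Let $a=\|Df^{-N}|_{F(f^Nx)}\|^{-1}\geq L^{-N}$. Then $|w^F|\geq(a-2\ell_1\eta)|v^F|$ and $|w^E|\leq(a/2+2\ell_1\eta)|v^F|$.
\end{proof}

\subsection{Proof of Theorem 2}

\textit{Proof of Theorem 2}. Let $\mathcal O$ be a finite cover by open sets of diameter less than $\varepsilon_0$. Fix $f$, $\mu$ and $\beta>0$. Put
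\[\varphi_k(x)=\log^+\big(4\ell_1\|Df^k|_{E(x)}\|\big)+\log^+\big(4\ell_1\|Df^{-k}|_{F(x)}\|\big).\]
The functions $\varphi_k/k$ are uniformly bounded and tend to zero almost everywhere by~\eqref{e.os}. Fix a multiple $k$ of $N$ with $\int\varphi_k\,d\mu\leq\beta k/8$. For $n=qk$, Markov's inequality shows that
\[X_n=\Big\{x:\sum_{i=0}^q\varphi_k(f^{ik}x)\leq\beta n/2\Big\}\]
has measure at least $1/2$. We discard a null set, so that Lemma~\ref{l.cone} holds along the orbits of $X_n$.

Let $n$ be large and $x\in X_n$. Suppose that $\dist(f^jx,f^jx')<\varepsilon_0$ for $0\leq j\leq n$, and that this distance is at most $e^{-\beta n}$ for $j=0$ and $j=n$. Put $v_i=\exp^{-1}_{f^{ik}x}(f^{ik}x')$. By Lemma~\ref{l.cone} there is $i_0$ such that $|v_i^F|<|v_i^E|$ for $i<i_0$ and $|v_i^F|\geq|v_i^E|$ for $i\geq i_0$.

If $i+1<i_0$ and $|v_i|\leq e^{-\beta n/2}$, then
\[|v_{i+1}|\leq2|v_{i+1}^E|\leq2\big(\ell_1\|Df^k|_{E(f^{ik}x)}\|+o(1)\big)|v_i|\leq e^{\varphi_k(f^{ik}x)}|v_i|,\]
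where $o(1)$ is uniform as $n\to\infty$. By induction, $|v_i|\leq e^{-\beta n/2}$ for all $i<i_0$. The same argument for $f^{-1}$ and $F$, starting from $i=q$, gives this bound for $i\geq i_0$. Hence $\dist(f^jx,f^jx')\leq L^ke^{-\beta n/2}$ for $0\leq j\leq n$.

Take a minimal subcover of $\bigvee_{j=0}^nf^{-j}\mathcal O$. Subdivide its elements according to the $e^{-\beta n}$-cells that contain $x$ and $f^nx$. This multiplies their number by $O(e^{2d\beta n})$. Each piece that meets $X_n$ lies in one Bowen ball of length $n$ and radius $2L^ke^{-\beta n/2}$. Lemma~\ref{l.facts}(4) gives $h_\mu(f)\leq h(f,\mathcal O)+2d\beta$. Now let $\beta\to0$.\qed

\section{Creation of horseshoes}

Fix $f_0$ and $\mathcal U$. Take $\mathcal V,\theta,\varrho_0$ from Lemma~\ref{l.glue}, and shrink $\mathcal V$ so that $\|Df^{\pm1}\|\leq L$ on it, with $L\geq2$. In this section $f\in\mathcal V$, and $\mu$ is an ergodic measure of $f$ with $h=h_\mu(f)>0$. In particular the periodic points have measure zero. We write $x_j=f^j(x)$.

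\subsection{Typical orbits}

\begin{lem}\label{l.typ}
Let $\delta,\beta>0$. There is a finite partition $\mathcal A$ such that for almost every $x$ and all large $n$:
\begin{enumerate}
\item $\mu(\mathcal A_n(x))\leq e^{-(h-\delta)n}$;
\item each ball $B(x_j,e^{-\beta n/2})$, $-n\leq j\leq3n$, lies in one atom of $\mathcal A$;
\item $\dist(x_i,x_j)\geq e^{-\beta n}$ for $-n\leq i<j\leq2n$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $M$ by finitely many small balls $B(p,\varrho)$, where each radius is a point of differentiability of the monotone function $\varrho\mapsto\mu(B(p,\varrho))$. Let $\mathcal A$ be the partition they generate. If the balls are small, then $h'=h_\mu(f,\mathcal A)>\max(0,h-\delta)$. Item 1 is the Shannon--McMillan--Breiman theorem. The points whose $a$-neighborhood meets two atoms have measure $O(a)$, so item 2 follows from the Borel--Cantelli lemma.

Let $k=\lfloor n\min\{1/2,\beta/(4\log L)\}\rfloor$. Suppose item 3 fails for $i<j$. By item 2, $x_{i+l}$ and $x_{j+l}$ lie in the same atom for $0\leq l<2k$. So $\mathrm{Ret}_k(x_{i+l})\leq3n$ for $0\leq l<k$. By Lemma~\ref{l.facts}(5), there are $k_0$ and a set $Y$ of positive measure on which $\mathrm{Ret}_{k'}\geq e^{k'h'/2}$ for all $k'\geq k_0$. By Birkhoff's theorem, for large $n$ any $k$ consecutive times in $[-n,3n]$ include a visit of $x$ to $Y$. Thus $e^{kh'/2}\leq3n$, which is false for large $n$.
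\end{proof}

\subsection{Closing a return}

The next lemma is the linear algebra behind the closing lemma of Pugh~\cite{Pu67}; see also~\cite{Mai86,Cr13}. We prove it in the form we need.

\begin{lem}\label{l.pugh}
Let $\vartheta,\eta\in(0,1)$, and let $\mathcal E_k$, $k\geq0$, be solid ellipsoids centered at $0$ in a Euclidean space $T$. There are a parallelepiped $Q$ centered at $0$, an integer $N_0$ and numbers $\rho_k>0$, $0\leq k<N_0$, with the following properties. First, $\rho_k\mathcal E_k\subset\eta Q$. Second, any $a,a'\in Q$ are joined by points $c_0=a,c_1,\dots,c_{N_0}=a'$ of $(1+\eta)Q$ with $c_{k+1}-c_k\in\vartheta\rho_k\mathcal E_k$.
\end{lem}

\begin{proof}
We use induction on $\dim T$, the case of dimension zero being trivial. Scale each $\mathcal E_k$ so that its longest semiaxis is $1$. A subsequence converges to a symmetric convex set $\mathcal E_\infty$, which spans a subspace $T''\neq0$. Apply the induction hypothesis, with $\eta/2$, to the orthogonal projections of the $\mathcal E_k$ on $T'=(T'')^\perp$. We obtain $Q'$, $N'$ and $\rho_k$ for $k<N'$.

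Choose $\rho>\sum_{k<N'}\rho_k$. Let $Q''\subset T''$ be a cube centered at $0$ with half side $2\rho/\eta$, and put $Q=Q'\times Q''$. Then $\frac\eta2Q$ contains $\rho\mathcal E_\infty$ and the sets $\rho_k\mathcal E_k$, $k<N'$. Lift to $T$ the steps that join the projections of $a$ and $a'$. The lifted steps lead from $a$, inside $(1+\frac\eta2)Q$, to a point $a''$ with $a'-a''\in T''$.

Fix $\rho_{N'}>0$ with $\rho_{N'}\mathcal E_{N'}\subset\eta Q$. Fix $q$, independent of $a$ and $a'$, so large that $(a'-a'')/q\in\vartheta\rho\mathcal E_\infty$. Choose $q$ indices $k>N'$ for which $\mathcal E_k$ is very close to $\mathcal E_\infty$. At these indices put $\rho_k=\rho$, and take a step in $\vartheta\rho\mathcal E_k$ very close to $(a'-a'')/q$. The total error then lies in $\vartheta\rho_{N'}\mathcal E_{N'}$, and we cancel it by the step of index $N'$. At the indices in between take zero steps and small $\rho_k$. All the new points are as close as we wish to the segment $[a'',a']\subset(1+\frac\eta2)Q$.
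\end{proof}

Fix $\eta>0$ with $(1+3\eta)^d\leq1.1$ and a nonperiodic point $z\in\operatorname{supp}\mu$. Identify a neighborhood of $z$ with a neighborhood of $0$ in $T_zM$ by $\exp_z$. Apply Lemma~\ref{l.pugh} with $\vartheta=\theta/4$ and $\mathcal E_k=\{v:|Df^k(z)v|\leq1\}$. Let $V$ be an open ball around $z$, so small that the sets $f^k(V)$, $0\leq k<N_0$, are disjoint and
\begin{equation}\label{e.bilip}
\tfrac12|Df^k(z)(v-w)|\leq\dist(f^kv,f^kw)\leq2|Df^k(z)(v-w)|
\end{equation}
for these $k$ and all $v,w\in V$. An \textit{$r$-box} is a set $\mathcal C=o+rQ$ such that $\widehat{\mathcal C}=o+(1+3\eta)rQ$ lies in $V$.

\begin{lem}\label{l.close}
There is $c_*>0$ such that the following holds for all small $r$. Let $\mathcal C$ be an $r$-box, let $a,a'\in\mathcal C$, and let $\tau$ be the translation sending $a$ to $a'$. There are disjoint balls $B_k$, $0\leq k<N_0$, of radii $O(r)$, and maps $H_k$ on them satisfying~\eqref{e.glue}, such that:
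\begin{enumerate}
\item if $g=f\circ H_k$ on the concentric balls of half the radii, then $g^{N_0}=f^{N_0}\circ\tau$ on $B(a,c_*r)$;
\item if $x_j\notin\widehat{\mathcal C}$ for $0<j<n$, then $\dist(x_j,B_k)\geq c_*r$ for $N_0\leq j<n$ and all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale Lemma~\ref{l.pugh} to $\mathcal C$, and let $\tau_k$ be the translation by $c_{k+1}-c_k$. Put $B_k=B(f^kc_k,r\rho_k/2)$ and $H_k=f^k\tau_kf^{-k}$. By~\eqref{e.bilip},
\[f^{-k}(B_k)\subset c_k+r\rho_k\mathcal E_k\subset o+(1+2\eta)rQ,\]
and $H_k$ moves the points of $B_k$ by at most $\theta r\rho_k/2$. Also $DH_k\to\Id$ uniformly as $r\to0$. Item 1 holds because the composition of the $\tau_k$ is $\tau$. For item 2, the point $x_{j-k}$ lies outside $\widehat{\mathcal C}$. So its distance to $f^{-k}(B_k)$ is at least a constant times $r$.
\end{proof}

Many orbits satisfy the hypothesis of item 2. This is a quantitative form of Ma\~n\'e's ergodic closing lemma~\cite{Man82}. The comparison of a box with its enlargement follows~\cite{Cr13}.

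\begin{lem}\label{l.ret}
Let $\mu(M\setminus X)\leq\mu(V)/10$. There are pairs $(r,n)$, with $r$ arbitrarily small and $n$ arbitrarily large, and families of $O(r^{-d})$ $r$-boxes, for which the following set has measure at least $n^{-2}$. It is the set of $x$ such that, for some box $\mathcal C$ of the family,
\begin{equation}\label{e.ret}
x_0,x_n\in\mathcal C\cap X\qquad\text{and}\qquad x_j\notin\widehat{\mathcal C}\quad(0<j<n).
\end{equation}
\end{lem}

\begin{proof}
Tile $T_zM$ by a grid of half open translates of $rQ$, and keep the tiles $\mathcal C$ with $\widehat{\mathcal C}\subset V$. Averaging over translations of the grid, we find one with $\sum\mu(\widehat{\mathcal C})\leq1.1\mu(V)$. For small $r$ we have $\sum\mu(\mathcal C)\geq0.9\mu(V)$, hence $\sum\mu(\mathcal C\cap X)\geq0.8\mu(V)$.

The first return map to $\widehat{\mathcal C}$ preserves $\mu|_{\widehat{\mathcal C}}$. So the points of $\mathcal C\cap X$ that it sends into $\mathcal C\cap X$ have measure at least $2\mu(\mathcal C\cap X)-\mu(\widehat{\mathcal C})$. The sum over the tiles is at least $\mu(V)/2$.

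Take any $n_1$ with $\sum_{n>n_1}n^{-2}<\mu(V)/4$. Periodic points have measure zero, so for small $r$ the return times up to $n_1$ contribute less than $\mu(V)/4$. Hence some return time $n>n_1$ contributes at least $n^{-2}$.
\end{proof}

\subsection{Patterns}

The gain of entropy is first produced for the linearized dynamics. For a point $y$ write $T=T_yM$ and $A_k=Df^k(y)$.

\begin{defn}
A \textit{$(t,K,J)$-pattern} at $y$ consists of a $K$-dense lattice $\mathbb L\subset T$ and $C^1$ diffeomorphisms $\Phi_k$ of $T$, $|k|\leq t$, which commute with the translations of $\mathbb L$ and satisfy:
\begin{itemize}
\item[(P1)] $\sup_v\|A_k(D\Phi_k(v)-\Id)A_k^{-1}\|<\theta$ for every $k$;
\item[(P2)] $\Phi=\Phi_t\circ\dots\circ\Phi_{-t}$ has at least $J$ disjoint $K$-branches, for the splitting $E(y)\oplus F(y)$ and the norm $\max(|v^E|,|v^F|)$.
\end{itemize}
The measure $\mu$ has \textit{gain} $c\geq0$ if, for every $\varepsilon>0$, almost every $y$ carries a $(t,e^{\varepsilon t},e^{4ct})$-pattern for all large $t$.
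\end{defn}

Every $\mu$ has gain $0$: take $\Phi_k=\Id$. To get a positive gain we start with Ma\~n\'e's exchange of directions, as used by Bochi--Viana~\cite{BV05}.

\begin{lem}\label{l.exch}
There is $N$, depending only on $\theta$ and $L$, with the following property. If $e,u\in T$ are unit vectors and $|A_Ne|\geq\frac12|A_Nu|$, there are linear automorphisms $S_0,\dots,S_{N-1}$ of $T$ with $\|A_k(S_k-\Id)A_k^{-1}\|<\theta/5$ and $S_{N-1}\cdots S_0u\in\mathbb Re$.
\end{lem}

\begin{proof}
Put $\alpha=\theta/10$. If the lines through $A_ke$ and $A_ku$ make an angle at most $\alpha$ for some $0\leq k<N$, one rotation at time $k$ suffices.

Otherwise put $\nu=\alpha\sin\alpha$. Let $S_0$ fix $e$ and send $u$ to $u+\nu e$. For $1\leq k\leq N-2$, let $S_k$ fix $u$ and multiply $e$ by $1+\nu$. In each case let $A_kS_kA_k^{-1}$ be the identity on the orthogonal complement of $A_ke$ and $A_ku$. Then $\|A_k(S_k-\Id)A_k^{-1}\|\leq\alpha$, and $u$ is sent to $u+\nu(1+\nu)^{N-2}e$. We have $|A_{N-1}e|\geq|A_{N-1}u|/(2L^2)$. So if $N$ is large, a rotation of angle at most $\alpha$ at time $N-1$ finishes the proof.
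\end{proof}

This is the integer $N$ of Theorem 3.

\begin{prop}\label{p.gain}
If $\mu$ is not $N$-dominated, then it has a positive gain.
\end{prop}

\begin{proof}
Choose $\ell_0\geq1$ such that the set $Y=\{\|\pi^E\|,\|\pi^F\|\leq\ell_0\}$ has measure larger than $1/2$. Put $\gamma=\theta/(4\ell_0)$ and $c=\gamma/12$. Almost every $y$ is Oseledets regular and visits $Y$ with frequency $\mu(Y)$ in both time directions. It also has an iterate $f^{k_0}y$, $k_0\geq1$, at which the domination inequality fails. Fix such a $y$, and write $E=E(y)$, $F=F(y)$. Below, $C$ denotes constants that depend on $y$ but not on $t$ or $J$.

\smallskip
\textit{Step 1: a tangency}. Apply Lemma~\ref{l.exch} at $f^{k_0}y$ and pull back to $T$. We get linear maps $S_k$, $k_0\leq k<k_0+N$, with $\|A_k(S_k-\Id)A_k^{-1}\|<\theta/5$, whose product $S$ satisfies $S(F)\cap E\neq0$. The inequalities are strict, so $S$ may be replaced by any nearby map. We may thus assume that the kernel of $\pi^FS|_F$ is a line $\mathbb Ru_0$.

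Let $\omega'$ be a covector with kernel $E+S(F)$, and put $\omega=\omega'\circ S$. Then $\omega'$ vanishes on $E$, $\omega$ vanishes on $F$, and neither is zero. Replacing $S$ by $U'SU$, where $U,U'$ are close to $\Id$ and preserve $E$ and $F$, replaces $\omega,\omega'$ by $\omega U$ and $\omega'U'^{-1}$. So we may also assume that $\omega$ is nonzero on the Oseledets space of $\chi^-$, and $\omega'$ on that of $\chi^+$.

\smallskip
\textit{Step 2: oscillations}. Choose $e\in E$ with $\omega(e)=1$. Choose a covector $\alpha$ that vanishes on $E$, with $\alpha(u_0)=1$, and $\nu>0$ with $\nu|\alpha||e|<\theta/5$. For an integer $J\geq1$ put
\[S_0(v)=v+\frac\nu J\sin\big(J\alpha(v)\big)\,e.\]
Then $S_0(0)=0$ and $\|DS_0-\Id\|<\theta/5$.

Let $\xi_1\in E$ and $\zeta_1\in F$. Put $\Delta=\omega'(\zeta_1)-\omega(\xi_1)$, and assume
\begin{equation}\label{e.delta}
|\Delta|\leq\nu/(2J).
\end{equation}
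The vector $\zeta_1-\pi^FS(\xi_1+\Delta e)$ lies in $F\cap\ker\omega'=\pi^FS(F)$. So it equals $\pi^FSu'$ for a unique $u'\in F\cap\ker\alpha$, which is linear in $(\xi_1,\zeta_1)$. For $1\leq j\leq J$ put
\[u_j=u'+\frac{2\pi j+\arcsin(J\Delta/\nu)}{J}\,u_0.\]
Then
\begin{equation}\label{e.solve}
S_0(\xi_1+u_j)=\xi_1+\Delta e+u_j,\qquad\pi^FSS_0(\xi_1+u_j)=\zeta_1.
\end{equation}
We have $|u_j|\leq C(1+|\xi_1|+|\zeta_1|)$, and the derivative of $u_j$ in $(\xi_1,\zeta_1)$ is bounded by $C$. For different $j$, the values $\alpha(u_j)$ lie in disjoint intervals.

\smallskip
\textit{Step 3: compression}. We now arrange~\eqref{e.delta}. Let $k<0$ with $f^ky\in Y$. Put $\omega_k=\omega\circ A_k^{-1}$, take a unit vector $w$ with $\omega_k(w)=|\omega_k|$, and set $e_k=A_k^{-1}\pi^Ew/|\omega_k|\in E$. Then
\[\omega(e_k)=1,\qquad|A_ke_k|\,|\omega_k|\leq\ell_0.\]
Evaluating $\omega$ on the Oseledets space of $\chi^-$ gives $|\omega_k|\geq e^{|k|\chi^-+o(|k|)}$. By~\eqref{e.os}, $|e_k|\leq e^{o(|k|)}$.

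The linear map $v\mapsto v-\gamma\omega(v)e_k$ multiplies $\omega$ by $1-\gamma$. Its conjugate by $A_k$ is within $\theta/4$ of $\Id$. Compose these maps over the times $k\in[-t,-1]$ with $f^ky\in Y$, the earliest acting first. For large $t$ there are at least $t/2$ such times. The result has the form
\[\Theta^-(v)=v-\omega(v)e^-,\qquad e^-\in E,\qquad|\omega(\Theta^-v)|\leq e^{-\gamma t/2}|\omega(v)|.\]
The vector $e^-$ is a combination of the $e_k$ with positive coefficients of sum less than $1$. So $|e^-|\leq e^{o(t)}$.

The same construction for $f^{-1}$, $F$ and $\omega'$ gives vectors $e_k\in F$ for the times $k\in[k_0+N,t]$ with $f^ky\in Y$. Composing the maps $v\mapsto v-\gamma\omega'(v)e_k$, the latest acting first, we get
\[\Theta^+(v)=v-\omega'(v)e^+,\qquad e^+\in F,\qquad|\omega'(\Theta^+v)|\leq e^{-\gamma t/2}|\omega'(v)|,\]
with $|e^+|\leq e^{o(t)}$. Put $M_t=1+|e^-|+|e^+|$ and $J=\lceil e^{\gamma t/3}\rceil\geq e^{4ct}$.

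Let $\xi\in E$ and $\zeta\in F$ have norm at most $1$. For large $t$, the vectors $\xi_1=\Theta^-\xi$ and $\zeta_1=\Theta^+\zeta$ satisfy~\eqref{e.delta}. The map $\Theta^-$ is the identity on $F$, and $\Theta^+$ is the identity on $E$. So by~\eqref{e.solve} the maps
\[\Psi_j(\xi,\zeta)=\big(\pi^ES(\xi_1+\Delta e+u_j),\ u_j\big),\qquad1\leq j\leq J,\]
are disjoint $CM_t$-branches of $(\Theta^+)^{-1}SS_0\Theta^-$.

\smallskip
\textit{Step 4: periodic extension}. The points $\xi_1+u_j$ and their successive images under $S_0,S_{k_0},\dots,S_{k_0+N-1}$ have norm at most $CM_t$. Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $|\psi'|\leq3/2$. Replace each of these $N+1$ maps by
\[v\mapsto v+\psi\big(|A_kv|/\varrho\big)\big(S_k(v)-v\big),\]
where $\varrho$ is a large constant times $M_t$. The new maps satisfy (P1), agree with the old ones near the points above, and are supported in a ball of radius $CM_t$.

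The covectors $\omega,\omega'$ are independent. Take linear coordinates on $T$ in which they are the first two coordinates, and let $\mathbb L=p\mathbb Z^d$. Here $p$ is a constant times $M_t$, so large that the $\mathbb L$-translates of that ball are disjoint and $p>8\max(|\omega|,|\omega'|)$. Extend the $N+1$ maps periodically. This defines $\Phi_0$ and $\Phi_k$ for $k_0\leq k<k_0+N$.

Let $\phi$ be a smooth $p$-periodic function with $|\phi'|\leq1$ and $\phi(a)=a$ for $|a|\leq p/8$. At the negative times of Step 3 put $\Phi_k(v)=v-\gamma\phi(\omega(v))e_k$. At the positive times of Step 3 let $\Phi_k$ be the inverse of $v\mapsto v-\gamma\phi(\omega'(v))e_k$. At all other times put $\Phi_k=\Id$. These maps satisfy (P1) and commute with $\mathbb L$. Nothing has changed along the branches, so the $\Psi_j$ are branches of $\Phi$. Since $CM_t\leq e^{\varepsilon t}$ for large $t$, this is a $(t,e^{\varepsilon t},e^{4ct})$-pattern.
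\end{proof}

\subsection{Placing patterns in the manifold}

From now on $\mu$ has gain $c\geq0$, and $\delta\in(0,\frac12)$ is fixed. Put $L_1=C_0L^d$ and fix $\chi\in(0,\chi^+)$. Choose positive constants
\begin{equation}\label{e.const}
b\leq\min\Big\{\frac\theta2,\frac\chi2\Big\},\quad\kappa\leq\frac{\delta}{2\log(4L_1)},\quad\varepsilon\leq\min\Big\{\frac{b\kappa}{16},\frac\delta{4d}\Big\},\quad\beta=\frac\delta{10d},
\end{equation}
and put $\kappa'=\min\{\kappa,\mu(V)/20\}$. By~\eqref{e.os} and Lusin's theorem, there are $\ell\geq1$ and a compact set $P$ with $\mu(M\setminus P)<\kappa'/4$, on which $E$ and $F$ are continuous and
\begin{equation}\label{e.pesin}
\|\pi^E\|,\|\pi^F\|\leq\ell,\qquad\|Df^k|_E\|\leq\ell e^{\varepsilon k},\qquad\|Df^{-k}|_F\|\leq\ell e^{-\chi k}\qquad(k\geq0).
\end{equation}
Put $K=e^{\varepsilon t}$ and $J=\lceil e^{4ct}\rceil$, where $t\geq N_0$ is fixed so large that:
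\begin{itemize}
\item $K\geq100\ell$ and $12^dC_0^2\delta^{-2}\leq e^{\delta t}$;
\item the points that carry a $(t,K,J)$-pattern have outer measure larger than $1-\kappa'/4$.
\end{itemize}
The second condition can be met because outer measure is continuous along increasing unions. Put $P^*=P\cap f^{2t}(P)\cap f^{-2t}(P)$.

For a scale $\lambda>0$ and $w\in P$, define the \textit{narrow} and the \textit{wide} norm on $T_wM$ as
\[\max\Big\{\frac{|v^E|}{K^{-3}\lambda},\frac{|v^F|}{K^{-3}\lambda}\Big\}\qquad\text{and}\qquad\max\Big\{\frac{|v^E|}{K^{4}\lambda},\frac{|v^F|}{K^{-3}\lambda}\Big\}.\]
Given a pattern at $y$ and a \textit{phase} $q\in T_yM$, define near $y$
\[\widehat\Phi_k\big(\exp_y(\lambda(q+v))\big)=\exp_y\big(\lambda(q+\Phi_k(v))\big),\qquad\widehat\Phi=\widehat\Phi_t\circ\dots\circ\widehat\Phi_{-t}.\]
By periodicity these maps move points by $O(\lambda)$.

\begin{lem}\label{l.place}
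Let $y\in P^*$ carry a $(t,K,J)$-pattern. There is $\eta_y>0$ such that the following holds for all $\lambda<\eta_y$ and all phases $q$.
\begin{enumerate}
\item For $|k|\leq t$, the derivative of $f^k\widehat\Phi_kf^{-k}$ is within $\theta$ of $\Id$ on $f^k(B(y,2\eta_y))$.
\item Let $x\in B(y,\eta_y)$ be such that $\lambda^{-1}\exp_y^{-1}x$ is within $1/K$ of $q+\mathbb L$. Let $w^-,w^+\in P$, and let $\tau:B(w^-,\lambda)\to M$ be $\eta_y$-close to the inclusion in the $C^1$ topology. Assume
\[\dist(\tau w^-,f^{-2t}x)\leq4K^{-4}\lambda,\qquad\dist(w^+,f^{2t}x)\leq4K^{-4}\lambda.\]
Then $\exp_{w^+}^{-1}\circ f^{2t}\circ\widehat\Phi\circ f^{2t}\circ\tau\circ\exp_{w^-}$ has $J$ disjoint $\frac12$-branches, from the narrow norm at $w^-$ to the wide norm at $w^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Item 1 follows from (P1) and the continuity of $Df^k$.

For item 2, put $A^-=Df^{2t}(f^{-2t}y)$ and $A^+=Df^{2t}(y)$. By~\eqref{e.const} and~\eqref{e.pesin}, $\|A^\pm|_E\|\leq\ell K^2$ and $\|(A^\pm)^{-1}|_F\|\leq K^{-9}$. Consider first the model maps
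\[G(v)=v_++A^+\big(\Phi(v_0+A^-(v-v_-))-v_0\big),\qquad|v_0|\leq K^{-1},\quad|v_\pm|\leq5K^{-4},\]
and use the narrow and wide norms of scale $1$. For $|\xi|,|\zeta|\leq K^{-3}$, the vectors
\[\xi_0=v_0^E+A^-(\xi-v_-^E),\qquad\zeta_0=v_0^F+(A^+)^{-1}(\zeta-v_+^F)\]
have length less than $1$. So each branch $\Psi$ of $\Phi$ gives the branch
\[(\xi,\zeta)\mapsto\Big(v_+^E+A^+\big(\Psi^s(\xi_0,\zeta_0)-v_0^E\big),\ \ v_-^F+(A^-)^{-1}\big(\Psi^u(\xi_0,\zeta_0)-v_0^F\big)\Big)\]
of $G$. Its two components have lengths at most
\[K^{-3}/20+\ell K^2(K+1)\leq K^4/4\quad\text{and}\quad K^{-3}/20+K^{-9}(K+1)\leq K^{-3}/4.\]
A variation of $(\xi,\zeta)$ of size $K^{-3}$ gives a variation of $(\xi_0,\zeta_0)$ of size at most $1$. It therefore gives variations of the two components of size at most $\ell K^3$ and $K^{-8}$. Thus $G$ has $J$ disjoint $\frac14$-branches.

Now take the map in the statement and divide all lengths by $\lambda$. Let $v_-$ be the coordinate of $\tau^{-1}f^{-2t}x$ in the chart at $w^-$, and $v_+$ the coordinate of $f^{2t}x$ in the chart at $w^+$. In the chart at $y$, move the origin to the point of $q+\mathbb L$ nearest to $x$, and let $v_0$ be the coordinate of $x$. These vectors obey the bounds above. Our map is the composition of a map sending $v_-$ to $v_0$, the map $\Phi$, and a map sending $v_0$ to $v_+$.

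As $\eta_y\to0$, the points $w^\pm\in P$ tend to $f^{\pm2t}y\in P$. So we can identify their tangent spaces by isomorphisms that are close to parallel transport and are isometric from $E$ to $E$ and from $F$ to $F$. The derivatives of the first and the third map then tend to $A^-$ and $A^+$, uniformly on the bounded sets involved. Hence our map is $C^1$ close to a model map on twice the narrow unit ball. The model maps form a compact family, so the persistence of branches gives item 2 for small $\eta_y$.
\end{proof}

The points of $P^*$ that carry a pattern have outer measure larger than $1-\kappa'$. By Lindel\"of's theorem there is a finite set $\mathcal Y$ of such points, each with a chosen pattern, such that
\[P^{**}=P^*\cap\bigcup_{y\in\mathcal Y}B(y,\eta_y/2)\]
has measure larger than $1-\kappa'$. Put $\Sigma=f^{-2t}(P^{**})$. Both $\Sigma$ and $f^{4t}(\Sigma)$ lie in $P$. For each $y\in\mathcal Y$ fix a set $\mathcal Q_y$ of at most $(3K^2)^d$ phases such that $\mathcal Q_y+\mathbb L$ is $1/K$-dense in $T_yM$.

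\subsection{A compatible family of returns}

\subsubsection{Words}

Take $\mathcal A$ from Lemma~\ref{l.typ}. Let $X$ be the set of $x\in\Sigma$ that satisfy, for all $n\geq n_1$, the conclusions of that lemma and
\[\#\{0\leq j<n:x_j\notin\Sigma\}\leq\kappa n.\]
For large $n_1$ we have $\mu(M\setminus X)\leq\mu(V)/10$. Take $(r,n)$ from Lemma~\ref{l.ret}, with $r$ small and $n$ large. All earlier choices are now fixed, and implied constants may depend on them. Define the scales
\[\lambda=e^{-4\beta n},\qquad\sigma=K^{-4}\lambda,\qquad R=K^5\lambda,\qquad R_1=e^{-3\beta n},\qquad R_2=e^{-2\beta n}.\]
A point satisfying~\eqref{e.ret} has $e^{-\beta n}\leq\dist(x_0,x_n)=O(r)$. So
\begin{equation}\label{e.scales}
\sigma<\lambda<R\ll R_1\ll R_2\ll e^{-\beta n}=O(r),
\end{equation}
where $\ll$ means that the ratio tends to zero.

Sort the points satisfying~\eqref{e.ret} by their box and by the $\sigma$-cells of $x_0$ and $x_n$. There are $O(e^{9d\beta n})$ classes, so one class has measure at least $e^{-\delta n}$. Call its box $\mathcal C$. Choose one point of this class in each atom of $\bigvee_{j=0}^{n-1}f^{-j}\mathcal A$ that it meets. We call the chosen points \textit{words}, and denote their set by $W_0$. By Lemma~\ref{l.typ}(1),
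\begin{equation}\label{e.W0}
\#W_0\geq e^{(h-2\delta)n}.
\end{equation}
By Lemma~\ref{l.typ}(2), two different words $x,x'$ satisfy
\begin{equation}\label{e.sep}
\dist(x_j,x'_j)\geq e^{-\beta n/2}\quad\text{for some }N_0\leq j<n.
\end{equation}
The times $j<N_0$ are excluded because $\dist(x_0,x'_0)\leq\sigma$.

Put $m=\lceil\kappa t\rceil$. We cut the time interval $[0,n)$ of each word into \textit{blocks} $[t_i,t_{i+1})$, starting from $t_0=0$. Given $t_i$, let $t'$ be the first time at least $t_i+4t+m$ with $x_{t'}\in\Sigma$. If $t'\leq n-4t-m$, put $t_{i+1}=t'$. Otherwise put $t_{i+1}=n$ and stop.

The \textit{body} of the block is $[t_i,t_i+4t)$, its \textit{center} is $t_i+2t$, and its \textit{tail} is $[t_i+4t,t_{i+1})$. The point at the center lies in $P^{**}$. Each tail has length at least $m$, and its endpoints $x_{t_i+4t}$, $x_{t_{i+1}}$ lie in $P$. The patterns will go in the bodies, and the trapping in the tails.

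Let $I$ be the number of blocks of a word, and $l_{\rm tot}=n-4tI$ the total length of its tails. Since $K\geq100$ and $\varepsilon\leq\kappa$, we have $\kappa t\geq1$ and $m\leq2\kappa t$. Therefore
\begin{equation}\label{e.blocks}
l_{\rm tot}\leq Im+\kappa n+4t+m\leq2\kappa n,\qquad(1-2\kappa)n\leq4tI\leq n.
\end{equation}

\subsubsection{Requests}

For each $R_2$-cell $\Omega$ that meets $P^{**}$, fix $y(\Omega)\in\mathcal Y$ with $\Omega\subset B(y(\Omega),\eta_{y(\Omega)})$. Each block of a word $x$ makes two \textit{requests}.
\begin{itemize}
\item Its \textit{body request} is a pair $(\Omega,q)$. Here $\Omega$ is the $R_2$-cell of $x_{t_i+2t}$. With $y=y(\Omega)$, the phase $q\in\mathcal Q_y$ is chosen so that $\lambda^{-1}\exp_y^{-1}x_{t_i+2t}$ is within $1/K$ of $q+\mathbb L$.
\item Its \textit{tail request} is the sequence $(D_0,\dots,D_l)$ of the $\sigma$-cells of $x_{t_i+4t},\dots,x_{t_{i+1}}$. We call $l$ its length.
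\end{itemize}
We consider only requests made by some word of $W_0$. A body request is \textit{near} a word $x$ if $\Omega$ meets $B(x_j,R_2)$ for some $-2t\leq j\leq n+2t$. A tail request is \textit{near} $x$ if one of its cells meets $B(x_j,4R)$ for some $0\leq j<n$. The requests made by $x$ are near $x$.

\begin{lem}\label{l.select}
There is a set $W\subset W_0$ with $\#W\geq e^{(h-10\delta)n}$ and the following property. If a request is made by a word of $W$ and is near $x\in W$, then $x$ makes it too.
\end{lem}

\begin{proof}
Activate the requests independently at random. A body request is activated with probability $\delta C_0^{-1}(3K^2)^{-d}$. A tail request of length $l$ is activated with probability $\delta C_0^{-1}(4K^9)^{-d}(4L_1)^{-l}$.

A ball of radius $R_2$ meets at most $C_0$ of the $R_2$-cells. So the probabilities of the body requests whose cell meets it add up to at most $\delta$. A ball of radius $4R$ meets at most $C_0(4K^9)^d$ of the $\sigma$-cells. The image of a $\sigma$-cell under $f$ or $f^{-1}$ meets at most $L_1$ of them. So at most $(l+1)C_0(4K^9)^dL_1^l$ tail requests of length $l$ have a cell that meets this ball. Their probabilities add up to at most $\delta\sum_{l\geq1}(l+1)4^{-l}\leq\delta$. Hence the probabilities of all requests near a given word add up to at most $3\delta n$.

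Say that $x$ \textit{survives} if the active requests near $x$ are exactly those that $x$ makes. Since $1-p\geq e^{-2p}$ for $0\leq p\leq1/2$, this has probability at least
\[\Big(\delta^2C_0^{-2}(12K^{11})^{-d}\Big)^{I}(4L_1)^{-l_{\rm tot}}e^{-6\delta n}\geq e^{-4\delta tI}e^{-\delta n}e^{-6\delta n}\geq e^{-8\delta n}.\]
We used~\eqref{e.const}, \eqref{e.blocks} and the choice of $t$. By~\eqref{e.W0}, the expected number of survivors is at least $e^{(h-10\delta)n}$. Let $W$ be the set of survivors in an outcome that reaches this number. A request made by a word of $W$ is active, which gives the stated property.
\end{proof}

Give each time $j\in[0,n)$ of a word of $W$ a \textit{label} $(u,k)$. If $j$ lies in a body, $u$ is the body request and $k$ is $j$ minus the center. If $j$ lies in a tail, $u$ is the tail request and $k$ is $j$ minus the first time of the tail.

\begin{clm}\label{c.label}
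Let $x,x'\in W$ and $0\leq j,j'<n$. Suppose that $j$ lies in a body of $x$ and $\dist(x_j,x'_{j'})\leq3R_1$, or that $j$ lies in a tail of $x$ and $\dist(x_j,x'_{j'})\leq3R$. Then the two times have the same label.
\end{clm}

\begin{proof}
Let $(u,k)$ be the label of $j$. In the first case $\dist(x_{j-k},x'_{j'-k})\leq3L^{2t}R_1<R_2$, so $u$ is near $x'$. Then $x'$ makes the request $u$, in a block with some center $i$, and $\dist(x'_i,x'_{j'-k})\leq2R_2$. By Lemma~\ref{l.typ}(3) and~\eqref{e.scales}, $i=j'-k$.

In the second case $u$ is again near $x'$. So $x'$ makes it in a tail that starts at some time $i$. Then $\dist(x'_{i+k},x'_{j'})\leq3R+\sigma$, and again $i+k=j'$.
\end{proof}

\subsection{Horseshoes from compatible returns: Proof of Theorem 3}

\subsubsection{The perturbation}

We use three kinds of local maps.

\smallskip
\textit{Closing}. Fix a word $x^*\in W$. Take the balls $B_k$, the maps $H_k$ and the translation $\tau$ of Lemma~\ref{l.close} for $a=x^*_n$ and $a'=x^*_0$.

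\smallskip
\textit{Bodies}. Let $(u,k)$ be a label with $u=(\Omega,q)$ and $|k|\leq t$. Let $Z_{u,k}$ be the set of points $x_j$, $x\in W$, whose time has this label. On $B(Z_{u,k},R_1)$ we use the map $f^k\widehat\Phi_kf^{-k}$ given by the pattern at $y(\Omega)$ and the phase $q$. It moves points by $O(\lambda)$, so it satisfies~\eqref{e.glue} by Lemma~\ref{l.place}(1).

\smallskip
\textit{Tails}. For each tail request $u$ made by a word of $W$, choose one tail that makes it, and let $w_u$ be the first point of that tail. If $l$ is the length of $u$, then $w_u$ and $f^lw_u$ lie in $P$. For $0\leq k<l$ and $p=f^kw_u$, on $B(p,R)$ we use the map
\[f^{-1}\circ\exp_{f(p)}\circ\big(e^{-b}Df(p)\big)\circ\exp_p^{-1}.\]
It fixes $p$, and its derivative tends uniformly to $e^{-b}\Id$ as $R\to0$. Since $b\leq\theta/2$, it satisfies~\eqref{e.glue}.

\smallskip
By Claim~\ref{c.label}, the domains of the body and tail maps are pairwise disjoint. They lie within $R_1$ of points $x_j$ with $x\in W$ and $N_0\leq j<n$. So they miss the balls $B_k$, by Lemma~\ref{l.close}(2) and~\eqref{e.scales}. Lemma~\ref{l.glue} glues all these maps into one $g\in\mathcal U$.

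The same two facts give one more property. Let $j\geq N_0$ be a time in a body of $x\in W$, with label $(u,k)$ and $|k|>t$. Then $B(x_j,R_1)$ meets none of the domains, so $g=f$ on it.

\subsubsection{The horseshoe}

Concatenate any bi-infinite sequence of words of $W$. Bodies and tails then alternate. To a tail with request $u$ of length $l$ we attach two exponential charts: one at $w_u$ with the wide norm, and one at $f^lw_u$ with the narrow norm. We show that the passages between consecutive charts have $\frac12$-branches along which they are iterates of $g$.

\smallskip
\textit{Along a tail}. Let $A=e^{-bl}Df^l(w_u)$. Since $l\geq\kappa t$, \eqref{e.const} and~\eqref{e.pesin} give
\[K^7\|A|_E\|\leq K^7\ell e^{-b\kappa t/2}\leq\ell/K,\qquad\|A^{-1}|_F\|\leq\ell e^{-b\kappa t}\leq\ell/K.\]
So $(\xi,\zeta)\mapsto(A\xi,A^{-1}\zeta)$ is a $\frac12$-branch of $A$, from the wide norm to the narrow norm. This is the trapping of the neutral directions. If $v$ lies in the source of this branch and $0\leq k\leq l$, then
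\[|e^{-bk}Df^k(w_u)v|\leq\ell|v^E|+\ell|(Av)^F|\leq2\ell K^4\lambda<R/2.\]
So near the source, $A$ is the expression of $g^l$ in the two charts.

\smallskip
\textit{Along a body}. Consider a body $[t_i,t_i+4t)$ of a word $x$. Let $w^-$ be the base point of the narrow chart of the preceding tail, and $w^+$ that of the wide chart of the following tail. Then $\dist(w^+,x_{t_i+4t})\leq\sigma$.

If $i>0$, then $\dist(w^-,x_{t_i})\leq\sigma$, and we put $\tau_i=\Id$. If $i=0$, the preceding tail is the last one of the preceding word, so $\dist(w^-,a)\leq2\sigma$. In this case put $\tau_0=\tau$. This map tends to the identity in the $C^1$ topology as $r\to0$, and $\dist(a',x_0)\leq\sigma$. So in both cases $\dist(\tau_iw^-,x_{t_i})\leq4\sigma$.

By Lemma~\ref{l.place}(2), the map $f^{2t}\widehat\Phi f^{2t}\tau_i$ has $J$ disjoint $\frac12$-branches between the two charts. We number them once and for all, for each body and each possible $w^-$.

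This map equals $g^{4t}$ on $B(w^-,\lambda)$. Indeed, when $i=0$ the first $N_0$ iterates give $f^{N_0}\tau$, by Lemma~\ref{l.close}(1). At every other time $j$ of the body, induction shows that the orbit is within $O(\lambda)\ll R_1$ of $x_j$. If $(u,k)$ is the label of $j$, then $g$ acts there as $f^{k+1}\widehat\Phi_kf^{-k}$ when $|k|\leq t$, and as $f$ otherwise.

\smallskip
\textit{Proof of Theorem 3}. Let $\mathcal S$ be the finite alphabet whose letters consist of a word $x\in W$ and a number in $\{1,\dots,J\}$ for each block of $x$. By Lemma~\ref{l.select} and~\eqref{e.blocks},
\[\#\mathcal S\geq e^{(h-10\delta)n}\,e^{c(1-2\kappa)n}.\]
A sequence in $\mathcal S^{\mathbb Z}$ determines a bi-infinite chain of $\frac12$-branches. Lemma~\ref{l.chain} turns this chain into an orbit of $g$. Let $\Pi:\mathcal S^{\mathbb Z}\to M$ assign to a sequence the point of this orbit at the beginning of the letter of index $0$. Then $\Pi$ is continuous and $g^n\circ\Pi=\Pi\circ\mathrm{shift}$.

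The map $\Pi$ is injective. At the times $N_0\leq j<n$ of each word $x$, the orbit is within $R_1$ of $x_j$. So by~\eqref{e.sep} the orbit determines the sequence of words. It then determines the numbers, because the branches are disjoint.

Hence $g^n$ on $\Lambda=\Pi(\mathcal S^{\mathbb Z})$ is conjugate to the full shift. The chart at time $0$ depends only on the letter of index $-1$. So the cones and norms of Lemma~\ref{l.chain} are continuous on $\Lambda$, and the cone criterion~\cite{KH95} shows that $\Lambda$ is hyperbolic for $g^n$. The $g$-orbit of $\Lambda$ is therefore a horseshoe. Since $2\kappa\leq\delta$,
\[\hs(g)\geq\frac1n\log\#\mathcal S\geq h+c-(10+c)\delta.\]
The gain $c$ does not depend on $\delta$, so $\sup_{\mathcal U}\hs\geq h_\mu(f)+c$. We can always take $c=0$. By Proposition~\ref{p.gain}, we can take $c>0$ when $\mu$ is not $N$-dominated.\qed

\begin{thebibliography}{99}

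\bibitem{As08}
M.~Asaoka, \emph{Hyperbolic sets exhibiting $C^1$-persistent homoclinic tangency for higher dimensions}, Proc. Amer. Math. Soc. \textbf{136} (2008), 677--686.

\bibitem{BV05}
J.~Bochi and M.~Viana, \emph{The Lyapunov exponents of generic volume-preserving and symplectic maps}, Ann. Math. \textbf{161} (2005), 1423--1485.

\bibitem{BGW07}
C.~Bonatti, S.~Gan, and L.~Wen, \emph{On the existence of non-trivial homoclinic classes}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1473--1508.

\bibitem{BCF18}
J.~Buzzi, S.~Crovisier, and T.~Fisher, \emph{The entropy of $C^1$-diffeomorphisms without a dominated splitting}, Trans. Amer. Math. Soc. \textbf{370} (2018), 6685--6734.

\bibitem{Cr10}
S.~Crovisier, \emph{Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems}, Ann. Math. \textbf{172} (2010), 1641--1677.

\bibitem{Cr13}
S.~Crovisier, \emph{Perturbation de la dynamique de diff\'eomorphismes en topologie $C^1$}, Ast\'erisque \textbf{354} (2013).

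\bibitem{Ge16}
K.~Gelfert, \emph{Horseshoes for diffeomorphisms preserving hyperbolic measures}, Math. Z. \textbf{283} (2016), 685--701.

\bibitem{Ka80}
A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 137--173.

\bibitem{KH95}
A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{LVY13}
G.~Liao, M.~Viana, and J.~Yang, \emph{The entropy conjecture for diffeomorphisms away from tangencies}, J. Eur. Math. Soc. \textbf{15} (2013), 2043--2060.

\bibitem{Mai86}
J.~Mai, \emph{A simpler proof of $C^1$ closing lemma}, Sci. Sinica Ser. A \textbf{29} (1986), 1020--1031.

\bibitem{Man82}
R.~Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. Math. \textbf{116} (1982), 503--540.

\bibitem{Ma75}
A.~Manning, \emph{Topological entropy and the first homology group}, Dynamical Systems, Warwick 1974, Lecture Notes in Math. 468, Springer, 1975, 185--190.

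\bibitem{Mi73}
M.~Misiurewicz, \emph{Diffeomorphism without any measure with maximal entropy}, Bull. Acad. Polon. Sci. \textbf{21} (1973), 903--910.

\bibitem{Ne78}
S.~Newhouse, \emph{Topological entropy and Hausdorff dimension for area preserving diffeomorphisms of surfaces}, Ast\'erisque \textbf{51} (1978), 323--334.

\bibitem{Ne89}
S.~Newhouse, \emph{Continuity properties of entropy}, Ann. Math. \textbf{129} (1989), 215--235.

\bibitem{OA26}
OpenAI, \emph{A $C^1$ counterexample to the entropy conjecture}, preprint (2026), github.com/openai/math.

\bibitem{OW93}
D.~Ornstein and B.~Weiss, \emph{Entropy and data compression schemes}, IEEE Trans. Inform. Theory \textbf{39} (1993), 78--83.

\bibitem{PPSS75}
J.~Palis, C.~Pugh, M.~Shub, and D.~Sullivan, \emph{Genericity theorems in topological dynamics}, Dynamical Systems, Warwick 1974, Lecture Notes in Math. 468, Springer, 1975, 241--250.

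\bibitem{Pu67}
C.~Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967), 956--1009.

\bibitem{Sh74}
M.~Shub, \emph{Dynamical systems, filtrations and entropy}, Bull. Amer. Math. Soc. \textbf{80} (1974), 27--41.

\bibitem{WL18}
W.~Wu and J.~Liu, \emph{Approximation property on entropies for surface diffeomorphisms}, arXiv:1803.06863.

\bibitem{XZ15}
Q.~Xiao and Z.~Zheng, \emph{$C^1$ weak Palis conjecture for nonsingular flows}, arXiv:1507.07781.

\bibitem{YZ18}
D.~Yang and J.~Zhang, \emph{Non-hyperbolic ergodic measures and horseshoes in partially hyperbolic homoclinic classes}, arXiv:1803.06572.

\bibitem{Yo87}
Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}
\end{document}
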